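\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.} }{\hfill$\Box$\par\medskip}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bt}{\mathbf t}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\Dim}{\mathrm{Dim}}

\begin{document}

\begin{center}
{\large\bf Thick points of planar Brownian motion:\\[4pt] crossings against occupation times}
\end{center}
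\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\noindent{\slshape\bfseries Summary.} Let $\cA_\alpha$ be the set of points from which a planar Brownian path makes $(\alpha+o(1))\log(1/r)$ crossings to distance $r$. A\"{\i}d\'ekon, Hu and Shi built a measure of dimension $2-\alpha$ on $\cA_\alpha$ for $0<\alpha<2$, and Bass, Burdzy and Khoshnevisan had conjectured that $2-\alpha$ is the dimension of the set. We disprove this conjecture. There is a constant $\kappa\in(0.629,\,0.755)$, given by a variational problem on Galton--Watson trees, such that $\cA_\alpha$ has dimension $2-\kappa\alpha$ and carries a measure of this dimension for $0<\alpha<2/\kappa$, and is empty for $\alpha>2/\kappa$. We also show that neither of the two usual definitions of a thick point implies the other. Some points which are thick for the occupation measure are even visited only once.
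\end{quote}

\section{Introduction}

\subsection{The problem and the main results}

A planar Brownian path visits certain points infinitely often (Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK}). How heavily a point is visited can be measured by counting crossings or by occupation times. This paper compares the two.

Write $\cB(x,r)$ and $\cC(x,r)$ for the open disc and the circle of centre $x$ and radius $r$. Under $\p$, let $(B_t)_{0\le t\le\zeta}$ be a planar Brownian motion started at $0$ and stopped on $\cC(0,1)$. Let $N_x(r)$ count its crossings from $x$ to $\cC(x,r)$. For $\alpha,a>0$, put
\begin{align*}
\cA_\alpha&:=\Big\{x:\ \lim_{r\to0^+}\frac{N_x(r)}{\log(1/r)}=\alpha\Big\},\\
\cO_a&:=\Big\{x:\ \lim_{r\to0^+}\frac1{r^2(\log r)^2}\int_0^\zeta 1_{\{B_t\in\cB(x,r)\}}\,\dd t=a\Big\}.
\end{align*}
The two endpoints of the path are left out of all such sets. For a measure $\mu$, let $\Dim(\mu)$ be the infimum of the Hausdorff dimensions of the Borel sets which carry $\mu$. The following results are known.

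\medskip
\noindent{\bf Theorem A (Bass, Burdzy and Khoshnevisan \cite{BBK}).} {\it For $0<\alpha<\frac12$, almost surely $\cA_\alpha$ carries a measure of dimension $2-\alpha$. For every $\alpha>0$, almost surely $\dimH\cA_\alpha\le\max(0,\,2-\alpha/\ee)$.}

\medskip
\noindent{\bf Theorem B (Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}).} {\it For $0<a\le2$, almost surely $\dimH\cO_a=2-a$.}

\medskip
Let $D$ be a bounded simply connected domain with piecewise analytic boundary. Let $z\ne z'$ each be a point of $D$ or a point near which $\partial D$ is analytic. As in \cite{AHS}, $\p_D^{z,z'}$ is the law of the Brownian excursion $(B_t)_{0\le t\le\zeta}$ from $z$ to $z'$ in $D$.

\medskip
\noindent{\bf Theorem C (A\"{\i}d\'ekon, Hu and Shi \cite{AHS}).} {\it For $0<\alpha<2$, $\p_D^{z,z'}$-almost surely, $\cA_\alpha\cap\cO_\alpha$ carries a finite measure $\mathcal M^\alpha_\infty$ with $\Dim(\mathcal M^\alpha_\infty)=2-\alpha$.}

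\medskip
It was conjectured in \cite{BBK} that $\dimH\cA_\alpha=2-\alpha$ for $0<\alpha<2$; see also \cite[Section 1.2]{J1}. Both the value of this dimension and the equivalence of the two definitions are left open in \cite{AHS}. Our main result shows that neither the dimension nor the range of $\alpha$ in Theorem C is the largest possible for a measure on $\cA_\alpha$, and replaces both by optimal ones.

The three theorems below hold under $\p$ and under every $\p_D^{z,z'}$.

\begin{theorem}\label{t:1}
The constant $\kappa$ defined in \eqref{kappa} satisfies
\begin{equation}\label{bounds}
0.6299\ldots=4^{-1/3}\ \le\ \kappa\ \le\ \sqrt5-1-\log\frac{1+\sqrt5}2=0.7548\ldots
\end{equation}
If $0<\alpha<2/\kappa$, there is a random probability measure $\mathcal N^\alpha$, almost surely carried by $\cA_\alpha\setminus\cO_\alpha$, such that
$$
\Dim(\mathcal N^\alpha)=\dimH\cA_\alpha=2-\kappa\alpha\qquad\mbox{a.s.}
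$$
If $\alpha>2/\kappa$, then $\cA_\alpha$ is almost surely empty.
\end{theorem}

So the conjecture fails for every $\alpha\in(0,2)$. The set $\cA_\alpha$ has positive dimension for $\alpha\le2.64$ and is empty for $\alpha\ge3.18$. We have no closed form for $\kappa$.

The next theorem prescribes the two thicknesses separately.

\begin{theorem}\label{t:2}
The function $\Phi$ defined in \eqref{Phi} satisfies $\Phi(b)\ge b$ for $b>0$, and
\begin{equation}\label{Phibound}
\Phi(b)\le b+\frac1b-1+\log b,\qquad 0<b\le2.
\end{equation}
Let $\alpha,a>0$ and $d:=2-\alpha\Phi(a/\alpha)$. If $d>0$, almost surely $\cA_\alpha\cap\cO_a$ has dimension $d$ and carries a random probability measure of dimension $d$. If $d<0$, it is almost surely empty. Moreover, for $0<a<2$,
$$
\dimH(\cO_a\setminus\cA_a)=2-a\qquad\mbox{a.s.}
$$
\end{theorem}

Since $\Phi(1)=1$, the case $a=\alpha$ contains the statement of Theorem C. Finally, a point of $\cO_a$ need not be a multiple point. Let $\mathcal S$ be the set of points visited exactly once.

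\begin{theorem}\label{t:3}
There is a constant $\kappa'\in[1,\infty)$ such that $\dimH(\cO_a\cap\mathcal S)=2-\kappa'a$ almost surely if $0<a<2/\kappa'$, and $\cO_a\cap\mathcal S=\varnothing$ almost surely if $a>2/\kappa'$.
\end{theorem}

\subsection{The constant $\kappa$ and an outline of the construction}

All trees are rooted, ordered and locally finite. For a tree $\tau$, let $Z_k$ be the size of generation $k$, let $N_k$ be the number of vertices of generation $k$ with infinitely many descendants, and let $\tau|_n$ be the restriction of $\tau$ to generations $0,\dots,n$. A finite tree $\bt$ of height $|\bt|=n$ defines the cylinder $[\bt]:=\{\tau:\tau|_n=\bt\}$. Let $\bP$ be the law of the critical Galton--Watson tree with offspring distribution $(2^{-j-1})_{j\ge0}$, so that
\begin{equation}\label{GW}
\bP[\bt]=\prod_{k=1}^{|\bt|}2^{-Z_{k-1}-Z_k}.
\end{equation}

For $s>0$, call a probability measure $\bQ$ on infinite trees {\it $s$-admissible} if, for some $C<\infty$,
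$$
\bQ[\bt]\le C\,\ee^{s|\bt|}\,\bP[\bt]\qquad\mbox{for every finite tree }\bt.
$$
For a Borel set $A$ of infinite trees, let $\gamma(A)\in[0,\infty]$ be the infimum of those $s$ for which $A$ carries an $s$-admissible measure. We define
\begin{align}
\kappa&:=\gamma\big(N_k/k\to1\big),\label{kappa}\\
\Phi(b)&:=\gamma\big(N_k/k\to1,\ Z_k/k^2\to b\big),\label{Phi}\\
\kappa'&:=\gamma\big(N_k=1\mbox{ for all }k,\ Z_k/k^2\to1\big).\nonumber
\end{align}

The crossings between nested curves of radii of order $\ee^{-hk}$ around a point $x$ form a tree whose law is close to $\bP$. In this tree, $N_k$ counts crossings from $x$, while $Z_k$ measures occupation time. For the sets $A$ above, we prove that the points whose tree lies in $A$ form a set of dimension $2-\gamma(A)/h$. The measures come from weighting each point by the density of an admissible $\bQ$.

The inequality $\kappa<1$ has the following origin. One can keep the infinite lines of descent and make the finite subtrees slightly subcritical. This lowers $\lim Z_k/k^2$ from $1$ to $b$, which saves $1-b$ in the exponent. The mismatch between $N_k$ and $Z_k$ costs only $O((1-b)^2)$.

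\subsection{Relation to earlier work}

The measures of Theorem C were obtained independently by Jego \cite{J1}, who went on to characterise them \cite{J2} and to construct a critical measure at the parameter $2$ \cite{J3}. To our knowledge, the best previous bounds on $\dimH\cA_\alpha$ were $2-\alpha$ and $2-\alpha/\ee$. Zhao and Zhao \cite{ZZ} recently studied a third notion of thickness, the Hausdorff measure of $\{t:B_t=x\}$, and proved that it has a deterministic bi-Lipschitz spectrum.

Several of our tools come from elsewhere. Second moment estimates for crossing counts, with a decoupling of the inner excursions, go back to \cite{DPRZ}. The Galton--Watson structure of these counts is exploited by Belius and Kistler \cite{BK}. Here the whole genealogy is needed, and not only the generation sizes. General target sets for tree-indexed processes were treated by Evans \cite{E} and Lyons \cite{L}. For $b=1$, the tree of Section \ref{s:upperPhi} is the tree with a Poisson skeleton of Abraham, Bouaziz and Delmas \cite{ABD}, a discrete counterpart of the Poisson process of loops in \cite{BBK,AHS}.

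The paper is arranged as follows.
\begin{itemize}
\item Section \ref{s:pre} gives general properties of $\gamma$.
\item Section \ref{s:change} bounds $\Phi$, $\kappa$ and $\kappa'$.
\item Section \ref{s:tree} attaches a tree to each point of the plane.
\item Section \ref{s:constr} constructs the measures and proves Theorems \ref{t:1}--\ref{t:3}.
\item Section \ref{s:disc} lists what remains open. The Appendix proves two auxiliary lemmas.
\end{itemize}
The letters $c$ and $C$ denote positive finite constants which may change from line to line.

\section{Preliminaries on trees}\label{s:pre}

The offspring generating function of $\bP$ is $u\mapsto1/(2-u)$. Iterating it gives
\begin{equation}\label{gf}
\bP(Z_n=0)=\frac n{n+1},\qquad \bE\Big(1+\frac1v\Big)^{Z_n}=1+\frac1{v-n}\quad(v>n).
\end{equation}
The cylinders generate the topology on infinite trees. For an integer $M\ge1$, the set
$$
\T_M:=\{\tau:\ 1\le Z_k\le Mk^3\mbox{ for all }k\ge1\}
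$$
is compact. Given a probability measure $\bQ$ on infinite trees, put $f_n(\tau):=\bQ[\tau|_n]/\bP[\tau|_n]$ if $Z_n\ge1$, and $f_n(\tau):=0$ otherwise. In this section, $A$ is a Borel set of infinite trees.

\begin{lemma}\label{l:basic}
{\rm(i)} Let $\bQ$ be $s$-admissible. If $W_n$ is a function of $\tau|_n$ and $\sup_n\bE\,\ee^{W_n}<\infty$, then $\limsup W_n/n\le s$, $\bQ$-a.s. In particular, $\limsup Z_n/n^2\le s$, $\bQ$-a.s.

{\rm(ii)} If $s>\gamma(A)$, then for some $M$ a compact subset of $A\cap\T_M$ carries an $s$-admissible measure.

{\rm(iii)} If $s>0$, $\bQ(A)=1$ and $\limsup\frac1n\log f_n\le s$, $\bQ$-a.s., then $\gamma(A)\le s$.
\end{lemma}

\begin{pf}
(i) We have $\bQ(W_n>(s+\varepsilon)n)\le C\ee^{-\varepsilon n}$, so the Borel--Cantelli lemma applies. By \eqref{gf} we may take $W_n=Z_n\log(1+\frac1{n+1})$.

(ii) By (i), an $s$-admissible measure on $A$ charges some $A\cap\T_M$, and hence a compact subset of it. Condition on this subset.

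(iii) Let $s'>s$. For large $C$, the event $\{f_n\le C\ee^{s'n}\mbox{ for all }n\}$ has positive $\bQ$-probability. Conditioning on it gives an $s'$-admissible measure.
\end{pf}

The upper bounds on dimensions use a version of Frostman's lemma, proved in Appendix \ref{a:1}.

\begin{lemma}\label{l:frostman}
Let $0<s<\gamma(A)$, $M\ge1$ and $\varepsilon>0$. Then $A\cap\T_M$ can be covered by cylinders $[\bt_i]$, each meeting $\T_M$, such that $\sum_i\ee^{s|\bt_i|}\,\bP[\bt_i]\le\varepsilon$.
\end{lemma}

\section{Changes of measure on trees}\label{s:change}

\subsection{A skeleton with tilted subtrees}\label{s:upperPhi}

\begin{proposition}\label{p:upper}
The bound \eqref{Phibound} holds.
\end{proposition}

\begin{pf}
Fix $b\in(0,2]$ and set
$$
\theta:=2-\frac2b\le1,\qquad c_k:=(k+1)^\theta,\qquad m_k:=\frac{c_k}{c_{k-1}},\qquad p_k:=\frac{m_k}{1+m_k}.
$$
Let $L_0:=1$, and let the increments $L_k-L_{k-1}$ be independent Poisson variables of mean $1$. We grow a tree with $L_k$ marked vertices in generation $k$, starting from a marked root. Generation $k$ is produced in two steps.
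\begin{enumerate}
\item Share $L_k$ marked children among the $L_{k-1}$ marked vertices of generation $k-1$, each receiving at least one. The $\binom{L_k-1}{L_{k-1}-1}$ possibilities are equally likely.
\item A vertex with $i\ge0$ marked children has $i+1$ slots before, between and after them. In each of the $Z_{k-1}+L_k$ slots, put an independent number of unmarked children, with law $((1-p_k)p_k^j)_{j\ge0}$ and mean $m_k$.
\end{enumerate}
Let $\bQ$ be the law of the tree with its marks erased. We check that it is carried by the set in \eqref{Phi}, and then estimate its density.

\smallskip
{\it Infinite lines.} Let $\pi_k$ be the probability that an unmarked vertex of generation $k$ has a descendant in generation $n$. Then $\pi_n=1$ and $1/\pi_{k-1}=1+1/(m_k\pi_k)$, so $1/\pi_k=\sum_{j=k}^nc_k/c_j$. This tends to infinity with $n$, because $\theta\le1$. Thus unmarked vertices have finite progeny, and $N_k=L_k\sim k$ almost surely.

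\smallskip
{\it Generation sizes.} By construction,
$$
\frac{Z_k}{c_k}-\frac{Z_{k-1}}{c_{k-1}}=\frac{(1+m_k)L_k}{c_k}+X_k,
$$
where the $X_k$ are martingale differences with $\e X_k^2=m_k(1+m_k)\,\e(Z_{k-1}+L_k)/c_k^2$. Taking expectations gives $\e Z_k=O(k^2)$, hence $\sum_k\e X_k^2/k^{4-2\theta}<\infty$. By martingale convergence and Kronecker's lemma, $X_1+\dots+X_k=o(k^{2-\theta})$. Therefore $Z_k\sim\frac2{2-\theta}k^2=bk^2$ almost surely.

\smallskip
{\it The density.} Given the earlier generations, a specified marked generation $k$ has probability
$$
\frac{\ee^{-1}}{(L_k-L_{k-1})!}\binom{L_k-1}{L_{k-1}-1}^{-1}(1-p_k)^{Z_{k-1}+L_k}\,p_k^{Z_k-L_k}.
$$
The set $U_n$ of marked vertices of generation $n$ determines all earlier marks, which sit on its ancestors. So the probability of a given value of $(\tau|_n,U_n)$ is
$$
q(\tau|_n,U_n)=\frac{\ee^{-n}}{(L_n-1)!}\prod_{k=1}^nm_k^{-L_k}(1-p_k)^{Z_{k-1}}p_k^{Z_k}.
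$$
Summing over the values of $(\tau|_n,U_n)$ shows that the random variable
$$
\frac{\bQ[\tau|_n]}{q(\tau|_n,U_n)\,L_n^2\binom{Z_n}{L_n}}
$$
has mean at most $\sum_{L\ge1}L^{-2}$. Almost surely, it is therefore less than $n^2$ for large $n$.

Put $\lambda_k:=\log m_k=\theta\log(1+1/k)$. Then $2p_k=\ee^{\lambda_k/2}/\cosh(\lambda_k/2)$ and $2(1-p_k)=\ee^{-\lambda_k/2}/\cosh(\lambda_k/2)$. Dividing by \eqref{GW}, we obtain almost surely
\begin{align*}
\log f_n\le{}&O(\log n)-n+\log\frac{\binom{Z_n}{L_n}}{L_n!}-\sum_{k=1}^n\lambda_kL_k\\
&+\sum_{k=1}^n\frac{\lambda_k}2(Z_k-Z_{k-1})-\sum_{k=1}^n(Z_k+Z_{k-1})\log\cosh\frac{\lambda_k}2 .
\end{align*}
Since $\binom ZL/L!\le(\ee^2Z/L^2)^L$, the third term is at most $(2+\log b+o(1))n$. After division by $n$, the three sums converge to $\theta$, $\theta b$ and $\theta^2b/4$ respectively; for the second one, sum by parts. Hence
$$
\limsup_{n\to\infty}\frac{\log f_n}n\le1+\log b-\theta+b\Big(\theta-\frac{\theta^2}4\Big)=b+\frac1b-1+\log b .
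$$
We conclude by Lemma \ref{l:basic} (iii).
\end{pf}

\subsection{A lower bound for $\kappa$}

\begin{proposition}\label{p:lower}
We have $\kappa\ge4^{-1/3}$.
\end{proposition}

\begin{pf}
Fix $0<\omega<4^{-1/3}$. For a large integer $H$, put $n:=\lceil H/2\rceil$ and $m:=\lfloor\omega n\rfloor$. For $1\le k<n$, let
$$
u_k:=\frac{k(k+3)}{(k+1)(k+2)},\qquad v_k:=1+\frac2k\,1_{\{k<m\}}.
$$
A vertex of generation $k\in[1,n)$ gets weight $u_kv_k$ if it has a descendant in generation $H$, and weight $u_k$ otherwise. Vertices of generation $H$ get weight $1+\frac1{2n}$, and all others get weight $1$. Let $\ee^{W_H}$ be the product of all the weights. We claim that
\begin{equation}\label{EW}
\bE\,\ee^{W_H}\le1\qquad\mbox{for large }H.
\end{equation}

Take a vertex of generation $k$, and multiply its weight by those of all its descendants. Let $F_k$ be the expectation of this product on the event that the progeny reaches generation $H$, and $G_k$ its expectation on the complement. As $H-n\in\{n-1,n\}$, \eqref{gf} gives $G_n\le\frac n{n+1}$ and $F_n=\frac1n+\frac1{n+1}$. For $1\le k<n$, as long as $F_{k+1}+G_{k+1}<2$,
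$$
G_k=\frac{u_k}{2-G_{k+1}},\qquad
F_k=\frac{u_kv_k}{2-G_{k+1}-F_{k+1}}-\frac{u_kv_k}{2-G_{k+1}}=\frac{v_kG_kF_{k+1}}{2-G_{k+1}-F_{k+1}}.
$$
The first relation propagates the bound $G_k\le\frac k{k+1}$. With $Y_k:=k(k+2)/F_k$, the second then gives
\begin{equation}\label{Y}
Y_k\ge v_k^{-1}\big(Y_{k+1}-(k+1)(k+2)\big).
\end{equation}
Positivity of the right-hand side guarantees the condition $F_{k+1}+G_{k+1}<2$.

Starting from $Y_n\ge n^3/2$, we get for $m\le k\le n$
$$
Y_k\ge\frac{n^3}2-\frac{n(n+1)(n+2)-k(k+1)(k+2)}3>0 .
$$
Since $\frac16+\frac{\omega^3}3>\omega^3$, it follows that $Y_m\ge m(m+1)(m+2)$ for large $H$. By \eqref{Y}, the inequality $Y_k\ge k(k+1)(k+2)$ then holds down to $k=1$. Thus $F_1\le\frac12$ and $G_1\le\frac12$, so $\bE\,\ee^{W_H}=1/(2-F_1-G_1)\le1$. This is \eqref{EW}.

Now let $\bQ$ be $s$-admissible and carried by $\{N_k/k\to1\}$. By Lemma \ref{l:basic} (i), $\bQ$-a.s., $\overline z:=\limsup Z_k/k^2$ is finite and $\limsup W_H/H\le s$. On the other hand,
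$$
W_H\ge Z_H\log\Big(1+\frac1{2n}\Big)+\sum_{k=1}^{n-1}Z_k\log u_k+\sum_{k=1}^{m-1}N_k\log\Big(1+\frac2k\Big).
$$
Divide by $H$. The first term has upper limit $\overline z$. The second has lower limit at least $-\overline z$, since $\log u_k\sim-2/k^2$. The third tends to $\omega$. Hence $s\ge\omega$.
\end{pf}

\subsection{A large tree with one infinite line}

\begin{proposition}\label{p:one}
We have $\kappa'<\infty$.
\end{proposition}

\begin{pf}
For $j\ge0$, let $g_j(k):=k\sin(\frac\pi2(\log_2k-j))$ if $2^j\le k\le2^{j+2}$, and $g_j(k):=0$ otherwise. These functions are $4$-Lipschitz, and $\sum_jg_j(k)^2=k^2$ for $k\ge2$.

Consider a tree of law $\bP$ whose root is placed in generation $2^j$. Let $E_j$ be the event that its generation $k$ has size in $[(g_j(k)+1)^2,(g_j(k)+2)^2]$ for all $2^j\le k\le2^{j+2}$, and that the next generation is empty. Uniformly over integers $i\ge1$ and reals $g\ge0$ with $|\sqrt i-g|\le6$,
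$$
\bP\big(g+1\le\sqrt{Z_{k+1}}\le g+2\ \big|\ Z_k=i\big)\ge c.
$$
For large $i$ this follows from the central limit theorem. For bounded $i$ it holds because $[(g+1)^2,(g+2)^2]$ contains an integer of bounded size. By the Markov property, $\bP(E_j)\ge c_0^{2^j}$ for some $c_0\in(0,1)$.

Start from an infinite ray. For every $j\ge0$, give its vertex of generation $2^j-1$ a second child, to the right of the ray, and attach there an independent tree of law $\bP(\cdot\mid E_j)$. The resulting tree has $N_k=1$ and $Z_k=k^2+O(k)$. The ray is its leftmost line, and each vertex of the ray has one or two children. So its law $\bQ$ satisfies, for $|\bt|=n$,
$$
\bQ[\bt]\le8^n\,\bP[\bt]\prod_{j:\,2^j\le n}\bP(E_j)^{-1}\le(8/c_0^2)^n\,\bP[\bt].
$$
Hence $\kappa'\le\log(8/c_0^2)$.
\end{pf}

\section{The crossing tree of a point}\label{s:tree}

In this section $B$ is a planar Brownian motion with an arbitrary starting point, and is not stopped. Fix $h>0$ and $\rho\in(0,1]$, and put $r_k:=\rho\,\ee^{-hk}$ for $k\ge0$.

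\subsection{Definition and law}

We replace circles by curves drawn on dyadic grids. Let $\eta\in(0,1)$. For $k\ge1$, let $\delta_k$ be the largest power of $2$ not exceeding $\eta r_kk^{-6}$. A {\it $k$-square} is a half-open square of the grid $\delta_k\mathbb Z^2$. Let $x_k$ be the centre of the $k$-square containing $x$. Let $D_k(x)$ be the interior of the union of the closed squares of this grid which meet $\cB(x_k,r_k)$, and let $\Gamma_k(x):=\partial D_k(x)$.

The set $D_k(x)$ lies between the discs $\cB(x,r_k\pm3\delta_k)$. We fix $\eta=\eta(h)$ so small that
\begin{equation}\label{round}
\cB\big(x,r_k\ee^{-hk^{-6}/10}\big)\subset D_k(x)\subset\cB\big(x,r_k\ee^{hk^{-6}/10}\big),\qquad k\ge1 .
\end{equation}
The grids are nested, so $D_1(x),\dots,D_k(x)$ depend only on the $k$-square containing $x$.

Call a pair $(x,T)$ {\it proper} if $B_0,B_T\notin D_1(x)$. For such a pair we define a tree $\tau_{x,T}$ with root $[0,T]$. Its vertices of generation $k\ge1$ are the connected components of $\{t\le T:B_t\in D_k(x)\}$ during which $B$ hits $\Gamma_{k+1}(x)$. Ancestry is inclusion, and siblings are ordered by time. Generations are finite by continuity of $B$. The restriction $\tau_{x,T}|_n$ depends on $x$ only through its $(n+1)$-square.

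A {\it step from level} $k\ge2$ is a passage of $B$ from $\Gamma_k(x)$ to $\Gamma_{k-1}(x)\cup\Gamma_{k+1}(x)$. It goes {\it up} if it ends on $\Gamma_{k+1}(x)$, and {\it down} otherwise. By \eqref{round} and optional stopping for $\log|B-x|$, from any point of $\Gamma_k(x)$, each direction has probability in
\begin{equation}\label{step}
\Big[\frac{1-\varepsilon_k}2,\ \frac{1+\varepsilon_k}2\Big],\qquad\varepsilon_k:=\frac1{5(k-1)^6}.
\end{equation}

The successive steps trace the contour of the tree. Thus specifying $\tau_{x,T}|_n$ amounts to specifying $Z_1$ and the directions of the successive steps from levels $2,\dots,n$. There are $Z_k$ up steps and $Z_{k-1}$ down steps from level $k$. On $\T_M$,
\begin{equation}\label{errors}
\sum_{k\ge2}(Z_{k-1}+Z_k)\,\varepsilon_k\le CM .
\end{equation}
The strong Markov property, \eqref{GW}, \eqref{step} and \eqref{errors} give, for every $x$ and every cylinder $[\bt]$ meeting $\T_M$,
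\begin{equation}\label{onepoint}
\p\big(\exists\,T:\ (x,T)\mbox{ is proper and }\tau_{x,T}\in[\bt]\big)\le C_M\,\bP[\bt].
\end{equation}

\subsection{Reading thickness from the tree}

\begin{lemma}\label{l:dict}
Almost surely, the following hold for all proper pairs $(x,T)$. Here $Z_k$ and $N_k$ refer to $\tau_{x,T}$, and $\cA_\alpha$, $\cO_a$, $\mathcal S$ to the path $B_{[0,T]}$.

{\rm(i)} $x\in\cA_\alpha$ if and only if $N_k/k\to\alpha h$, and $x\in\mathcal S$ if and only if $N_k=1$ for all $k$.

{\rm(ii)} $Z_k=O(k^3)$.

{\rm(iii)} $x\in\cO_a$ if and only if $Z_k/k^2\to ah$.
\end{lemma}

\begin{pf}
(i) By compactness, a vertex has infinitely many descendants exactly when $B$ visits $x$ during it. So $N_k$ is the number of components of $\{t\le T:B_t\in D_k(x)\}$ which contain a visit to $x$. By \eqref{round}, $N_x(r_{k-1})\le N_k\le N_x(r_{k+1})$ for large $k$, which gives the first assertion. The second holds because $B$ is constant on no interval, so that two visits to $x$ lie in different components for large $k$.

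(ii) Fix a $(k+1)$-square. From $\Gamma_k$, the motion reaches $\Gamma_1$ before $\Gamma_{k+1}$ with probability at least $1/(2k)$, again by optional stopping. Hence the $i$-th passage from $\Gamma_2$ to $\Gamma_1$ produces more than $k^3$ vertices of generation $k$ with probability at most $\ee^{-k^2/2}$. Sum over $i\le k$ and over the $\ee^{O(k)}$ squares which meet $\cB(0,k)$. By the Borel--Cantelli lemma, almost surely every proper pair has $Z_k\le Z_1k^3$ for large $k$.

(iii) Fix $\varepsilon\in(0,\frac12)$ and $u\in(0,\ee^{-3h/2}]$. Let $y$ be the centre of a $(k+1)$-square, and let $r=ur_k$. Let $hr^2\xi_i$ be the time spent in $\cB(y,r)$ during the $i$-th passage from $\Gamma_{k+1}(y)$ to $\Gamma_k(y)$.

If $r\le|w-y|\le R$, Brownian motion from $w$ spends mean time $r^2\log(R/|w-y|)$ in $\cB(y,r)$ before leaving $\cB(y,R)$. By \eqref{round}, the conditional mean of $\xi_i$ given the past is therefore $1+O(k^{-6})$. Each passage ends before the exit from $\cB(y,r_{k-1})$, so by scaling $\xi_i$ has a conditional exponential moment bounded uniformly in $k$, $y$ and $i$. Chernoff's bound gives, for large $k$ and all $J\ge1$,
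$$
\p\big(|\xi_1+\dots+\xi_J-J|>\varepsilon J\big)\le2\ee^{-cJ}.
$$
Sum over $J\ge\varepsilon k^2$ and over the squares which meet $\cB(0,k)$, and use monotonicity in $J$ for the smaller values. Almost surely, for large $k$ and all these squares,
$$
|\xi_1+\dots+\xi_J-J|\le\varepsilon J+2\varepsilon k^2\qquad\mbox{for all }J\ge0 .
$$
If $x$ lies in the square and $J=Z_k$, then $hr^2(\xi_1+\dots+\xi_J)$ is the time spent in $\cB(y,r)$ up to $T$.

Since $|x-y|=o(r_k)$, every disc $\cB(x,r)$ with $r_{k+3}\le r\le r_{k+2}$ lies between two discs $\cB(y,ur_k)$ of nearly equal radii, with $u$ in a fine finite set. Take a sequence of such sets, and let $\varepsilon\to0$ along a sequence. Almost surely, for every proper pair,
$$
\sup_{r_{k+3}\le r\le r_{k+2}}\Big|\frac1{hr^2}\int_0^T1_{\{B_t\in\cB(x,r)\}}\,\dd t-Z_k\Big|=o(Z_k+k^2).
$$
As $(\log r)^2\sim h^2k^2$ in this range, (iii) follows.
\end{pf}

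\section{Construction of the measures}\label{s:constr}

Let $(E,h,A)$ be one of the rows of the following table.
$$
\begin{array}{c|c|c|c}
E&h&A&\gamma(A)\\\hline
\cA_\alpha&1/\alpha&\{N_k/k\to1\}&\kappa\\
\cA_\alpha\cap\cO_a&1/\alpha&\{N_k/k\to1,\ Z_k/k^2\to a/\alpha\}&\Phi(a/\alpha)\\
\cO_a\cap\mathcal S&1/a&\{N_k\equiv1,\ Z_k/k^2\to1\}&\kappa'\\
\cO_a&1/a&\{Z_k/k^2\to1\}&1
\end{array}
$$
The last entry is at least $1$ by Lemma \ref{l:basic} (i), and at most $\Phi(1)\le1$. By Lemma \ref{l:dict}, almost surely, for all proper pairs, $x$ belongs to the set $E$ of $B_{[0,T]}$ if and only if $\tau_{x,T}\in A$. We write $I_\beta(\nu):=\iint|x-y|^{-\beta}\,\nu(\dd x)\,\nu(\dd y)$.

\begin{theorem}\label{t:transfer}
Put $d:=2-\gamma(A)/h$. The following hold under $\p$ and under $\p_D^{z,z'}$.

{\rm(i)} Almost surely, $\dimH E\le d$ if $d\ge0$, and $E=\varnothing$ if $d<0$.

{\rm(ii)} If $0<\beta<d$, there is a random probability measure $\nu_\beta$ such that, almost surely, $\nu_\beta(E)=1$ and $I_\beta(\nu_\beta)<\infty$.
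\end{theorem}

We first deduce the results of the Introduction.

\medskip
\begin{pf}[Proof of Theorems \ref{t:1}, \ref{t:2} and \ref{t:3}]
Suppose that $d>0$, and choose $0<\beta_i<d$ with $\beta_i\uparrow d$. A measure of finite $\beta$-energy vanishes on Borel sets of dimension less than $\beta$. Hence $\nu:=\sum_{i\ge1}2^{-i}\nu_{\beta_i}$ satisfies
$$
d\le\Dim(\nu)\le\dimH E\le d .
$$
Together with Theorem \ref{t:transfer} (i), this gives the dimension formulas and the emptiness statements.

For $E=\cA_\alpha$, we have $4^{-1/3}\le\kappa\le\Phi(b)$ for every $b$. Taking $b=(\sqrt5-1)/2$ in \eqref{Phibound} gives \eqref{bounds}. In particular $\kappa<1$, so we can choose all $\beta_i>\max(0,2-\alpha)$. By the last row of the table, $\mathcal N^\alpha:=\nu$ then gives no mass to $\cO_\alpha$.

The bounds $\Phi(b)\ge b$ and $\kappa'\ge1$ follow from Lemma \ref{l:basic} (i), and $\kappa'<\infty$ is Proposition \ref{p:one}. Finally, $\cO_a\setminus\cA_a$ is contained in $\cO_a$ and contains $\cA_\alpha\cap\cO_a$ for every $\alpha\ne a$. Let $\alpha\to a$ along a sequence. Since $\Phi(b)\to1$ as $b\to1$, we get $\dimH(\cO_a\setminus\cA_a)=2-a$.
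\end{pf}

The next three subsections prove Theorem \ref{t:transfer}.

\subsection{Proof of Theorem \ref{t:transfer} (i)}

Consider first the unstopped motion of Section \ref{s:tree}. Let $\beta\ge0$ with $\beta>d$. Choose $s>0$ with $(2-\beta)h<s<\gamma(A)$. Fix $\rho$ and $M$. Let $E^*$ be the set of $x\in\cB(0,M)$ such that $\tau_{x,T}\in A\cap\T_M$ for some proper pair $(x,T)$.

Take the cylinders $[\bt_i]$ of Lemma \ref{l:frostman}, and put $n_i:=|\bt_i|$. For each $i$, keep the $(n_i+1)$-squares which meet $\cB(0,M)$ and on which the event in \eqref{onepoint} occurs for $\bt_i$. These squares cover $E^*$. The sum of the $\beta$-th powers of their diameters has expectation at most
$$
C\sum_i\delta_{n_i+1}^{\beta-2}\,\bP[\bt_i]\le C\sum_i\ee^{sn_i}\,\bP[\bt_i]\le C\varepsilon,
$$
where $C$ does not depend on $\varepsilon$. So almost surely $\dimH E^*\le\beta$, and $E^*=\varnothing$ if $\beta=0$.

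Take the union over $M\ge1$ and $\rho\in\{2^{-j}:j\ge0\}$, and apply Lemma \ref{l:dict}. This proves (i) for the union over all $T$ of the sets $E$ of $B_{[0,T]}$, and in particular under $\p$.

Under $\p_D^{z,z'}$, let $T_j$ be the hitting time of $\cC(z,1/j)$, for large $j$. A point of $E$ differs from $z$ and $z'$. It therefore belongs to the set $E$ of $B_{[T_j,T_j+t]}$ for some $j$ and some rational $t$ with $T_j+t<\zeta$. After $T_j$, the excursion is a Doob transform of killed Brownian motion. So on $\{T_j+t<\zeta\}$, the law of this piece is absolutely continuous with respect to that of Brownian motion, and (i) follows.\hfill$\Box$

\subsection{A two-point estimate}

We work under $\p$, with $\rho=\frac1{10}$. Let $K$ be the set of points of $[\frac14,\frac12]^2$ which, for every $k\ge1$, are at distance at least $\delta_k/(10k^2)$ from the lines of the grid $\delta_k\mathbb Z^2$. It is compact. It has positive area, because $\sum_k4/(10k^2)<1$. For $x\in K$ the pair $(x,\zeta)$ is proper, and we write $\tau_x:=\tau_{x,\zeta}$.

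Let $s>\gamma(A)$. By Lemma \ref{l:basic} (ii), fix an $s$-admissible $\bQ$ carried by a compact set $F\subset A\cap\T_M$. Let $f_n$ be its densities, as in Section \ref{s:pre}.

\begin{proposition}\label{p:two}
Let $s'>s$. There are constants $c$ and $C$ such that, for all $n\ge1$ and all distinct $x,y\in K$,
$$
c\le\e f_n(\tau_x)\le C,\qquad\e\big[f_n(\tau_x)f_n(\tau_y)\big]\le C\,|x-y|^{-s'/h}.
$$
\end{proposition}

The proof uses a classical contraction property of positive kernels, checked in Appendix \ref{a:2}. For a finite kernel $V$ with $V1>0$, write $\overline V(w,\cdot):=V(w,\cdot)/V1(w)$.

\begin{lemma}\label{l:forget}
Let $V=V^{(1)}\cdots V^{(q)}$ be a product of nonzero finite kernels. Suppose that $V^{(j)}(w,\cdot)\le\Lambda V^{(j)}(w',\cdot)$ for all $j,w,w'$, where $\Lambda>1$. Then for all $w,w'$,
$$
\overline V(w,\cdot)\le(1+\chi_q)\,\overline V(w',\cdot),\qquad\chi_q:=\Lambda^2(1-\Lambda^{-2})^{q-1}.
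$$
\end{lemma}

\begin{pf}[Proof of Proposition \ref{p:two}]
From $0$, or from a point of $\Gamma_1(x)$, each of $\Gamma_2(x)$ and $\cC(0,1)$ is hit before the other with probability at least $c$. As $Z_1\le M$ on $\T_M$, \eqref{step} and \eqref{errors} give
$$
c\,\bP[\bt]\le\p(\tau_x\in[\bt])\le C\,\bP[\bt]
$$
whenever $[\bt]$ meets $\T_M$. The first assertion follows.

\smallskip
{\it Separation.} Let $m_0$ be a large constant, and let $m$ be the least integer $m\ge m_0$ with $r_{m+1}<|x-y|$. Put
$$
q:=\lceil\sqrt m\,\rceil,\qquad\ell:=m+q,\qquad\ell':=m+2q .
$$
For $k\le m+2$, the curve $\Gamma_k(x)$ lies on the lines of the grid $\delta_{m+2}\mathbb Z^2$. Since $y\in K$, it is at distance at least $c\,r_mm^{-8}$ from $y$. For $k\ge m+3$, the curve lies in $\cB(x,r_{m+2})$, so its distance from $y$ is at least $r_{m+1}-r_{m+2}$. If $m_0$ is large enough, it follows that
\begin{equation}\label{sep}
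\overline{D_\ell(y)}\cap\Gamma_k(x)=\varnothing\qquad\mbox{for all }k\ge1 .
\end{equation}

\smallskip
{\it Decoupling.} Let $n>\ell'$. Let $\bt$ have height $n$, with $\bQ[\bt]>0$, and put $\bt':=\bt|_{\ell'}$. We claim that
\begin{equation}\label{decouple}
\e\big[f_n(\tau_x)1_{\{\tau_y\in[\bt]\}}\big]\le C\,\frac{\bP[\bt]}{\bP[\bt']}\,\e\big[f_n(\tau_x)1_{\{\tau_y\in[\bt']\}}\big].
\end{equation}

Cut the path into {\it inner} pieces, which are its successive passages from $\Gamma_{\ell'}(y)$ to $\Gamma_\ell(y)$, and the remaining {\it outer} pieces. By \eqref{sep}, $\tau_x$ is a function of the outer pieces. The events $\{\tau_y\in[\bt]\}$ and $\{\tau_y\in[\bt']\}$ prescribe the same number $J\le M\ell^3$ of inner pieces, and put the same conditions on the outer pieces. In each inner piece, they prescribe the steps around $y$ from levels at most $n$ and at most $\ell'$ respectively.

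For $w\in\Gamma_{\ell'}(y)$, let $R_i(w,\dd v)$ be the probability that an inner piece started at $w$ obeys the $i$-th prescription of $\bt$ and ends in $\dd v$. Define $R_i'$ in the same way from $\bt'$. By \eqref{step} and \eqref{errors},
\begin{equation}\label{masses}
\prod_{i=1}^J\sup_w\frac{R_i1(w)}{R_i'1(w)}\le C\prod_{k=\ell'+1}^n2^{-Z_{k-1}(\bt)-Z_k(\bt)}=C\,\frac{\bP[\bt]}{\bP[\bt']}.
\end{equation}

An inner piece makes at least $q$ steps, and its last $q$ steps are from levels in $(\ell,\ell']$. Both events therefore prescribe these last steps, and in the same way. By the strong Markov property, $R_i$ and $R_i'$ have a common right factor $V_i$, the product of the kernels of these $q$ steps.

The kernel of a step from level $k$ is harmonic, as a function of the starting point $w$, in the annulus $\{w:|\log(|w-y|/r_k)|<h/2\}$. By \eqref{round} and Harnack's inequality, Lemma \ref{l:forget} applies to $V_i$, with $\Lambda$ depending only on $h$. Both $\overline{R_i}(w,\cdot)$ and $\overline{R_i'}(w,\cdot)$ are mixtures of the measures $\overline{V_i}(w',\cdot)$. Hence
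$$
R_i(w,\cdot)\le(1+\chi_q)\,\frac{R_i1(w)}{R_i'1(w)}\,R_i'(w,\cdot).
$$

By the strong Markov property again, the two expectations in \eqref{decouple} are the same iterated integral over the outer pieces. The pieces are linked by the kernels $R_i$ in the first, and by the kernels $R_i'$ in the second. Since $(1+\chi_q)^{M\ell^3}$ is bounded in $m$, \eqref{masses} gives \eqref{decouple}.

\smallskip
{\it Conclusion.} Multiply \eqref{decouple} by $\bQ[\bt]/\bP[\bt]$ and sum over $\bt$. By admissibility,
$$
\e\big[f_n(\tau_x)f_n(\tau_y)\big]\le C\,\e\big[f_n(\tau_x)f_{\ell'}(\tau_y)\big]\le C\ee^{s\ell'}.
$$
For $n\le\ell'$, the final bound follows directly from $f_n\le C\ee^{sn}$. Lastly, $\ee^{s\ell'}\le C\ee^{s'm}\le C|x-y|^{-s'/h}$.
\end{pf}

\subsection{Proof of Theorem \ref{t:transfer} (ii)}

{\it Positive probability.} Choose $\gamma(A)<s<s'$ with $\beta+s'/h<2$. In the setting of the previous subsection, define
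$$
\mu_n(\dd x):=f_n(\tau_x)\,1_K(x)\,\dd x,\qquad S_n:=\{x\in K:f_n(\tau_x)>0\}.
$$
The sets $S_n$ decrease. Each is a finite union of intersections of $K$ with $(n+1)$-squares, and is compact because $K$ avoids the grid lines. If $x\in S:=\bigcap_nS_n$, then $\tau_x$ is infinite and every cylinder containing it meets $F$. Hence $\tau_x\in F$, so $S\subset E$ almost surely.

By Proposition \ref{p:two},
$$
\e\mu_n(K)\ge c,\qquad\e[\mu_n(K)^2]\le\e I_\beta(\mu_n)\le C .
$$
The Paley--Zygmund and Markov inequalities give constants $p>0$ and $C_1$, independent of $n$, such that with probability at least $p$ the set $S_n$ carries a probability measure of $\beta$-energy at most $C_1$. These events decrease in $n$. On their intersection, $S$ carries such a measure too, by weak compactness and lower semicontinuity of the energy. We then call the path {\it good}. This has probability at least $p$.

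To a good path we assign the probability measure of least $\beta$-energy on $S$. It is unique because $0<\beta<2$ (Landkof \cite[Chapter II]{La}). It is therefore the weak limit of the minimisers for the sets $S_n$. Each $S_n$ takes finitely many values, so this choice is measurable.

\medskip
\noindent{\it Probability one.} Now work under $\p$ or $\p_D^{z,z'}$. Let $D'$ be the unit disc in the first case, and $D\setminus\{z'\}$ in the second. Let $\sigma$ be the hitting time of a fixed small circle centred at $B_0$. Given the past, $B_{\sigma+\cdot}$ is a Doob transform of Brownian motion killed on leaving $D'$, by a positive harmonic function on $D'$.

Consider the integers $j\ge1$ with $2^{-j}<\mathrm{dist}(B_\sigma,\partial D')$. Let $\sigma_j$ be the first time after $\sigma$ at which $|B-B_\sigma|=2^{-j}$. Translate, rotate and rescale $B_{[\sigma,\sigma_j]}$ into a path $B^{(j)}$ from $0$ to $\cC(0,1)$, sending the outward normal of the small circle at $B_\sigma$ to the positive horizontal direction.

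If $B_{\sigma+\cdot}$ were a Brownian motion, each $B^{(j)}$ would have law $\p$. Infinitely many of them would be good with probability at least $p$, and hence with probability one by Blumenthal's zero--one law. Up to time $\sigma_j$, the Doob transform is equivalent to Brownian motion, so the same conclusion holds for it.

When $B^{(j)}$ is good, let $\nu^{(j)}$ be its measure, mapped back to the original plane. The definition of $E$ is invariant under translations, rotations and Brownian scaling. So $\nu^{(j)}$ is carried by the set $E$ of $B_{[\sigma,\sigma_j]}$.

It remains to check that the rest of the path does not interfere. As $K$ lies in the open right half-plane, $B_{[0,\sigma]}$ misses the support of $\nu^{(j)}$. Points of $D'$ are polar, so by the Markov property at $\sigma_j$ and Fubini's theorem, the range of $B_{[\sigma_j,\zeta]}$ is almost surely $\nu^{(j)}$-null. Thus $\nu^{(j)}$-almost every point has a neighbourhood which is visited only during $[\sigma,\sigma_j]$, and it belongs to the set $E$ of the whole path. This holds almost surely for all good $j$ at once. We take $\nu_\beta:=\nu^{(j)}$ for the least good $j$.\hfill$\Box$

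\section{Further questions}\label{s:disc}

The value of $\kappa$ within the interval \eqref{bounds} remains unknown. We have $\kappa\le\inf_b\Phi(b)$, and we have not proved equality. At $\alpha=2/\kappa$, Theorem \ref{t:transfer} shows that $\cA_\alpha$ has dimension zero, but does not decide whether it is empty. Finally, unlike $\mathcal M^\alpha_\infty$, the measure $\mathcal N^\alpha$ depends on choices made in its construction. We do not know whether $\cA_\alpha$ carries a conformally covariant measure of dimension $2-\kappa\alpha$.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{l:frostman}}\label{a:1}

We adapt the classical proof of Frostman's lemma for Borel sets; compare \cite[Appendix B]{BP}. Give the cylinder $[\bt]$ the weight $\ee^{s|\bt|}\bP[\bt]$, and write $w(\mathcal U)$ for the total weight of a family $\mathcal U$ of cylinders. For $G\subset\T_M$, let $\psi(G)\le1$ be the infimum of $w(\mathcal U)$ over the covers $\mathcal U$ of $G$. We must show that $\psi(A\cap\T_M)=0$. Note that two cylinders are nested or disjoint, and that each is contained in finitely many others.

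We first check that $G_i\uparrow G$ implies $\psi(G_i)\uparrow\psi(G)$. Choose covers $\mathcal U_i$ of $G_i$ by disjoint cylinders, with $w(\mathcal U_i)\le\psi(G_i)+\varepsilon2^{-i}$. Let $\mathcal V_i$ consist of the maximal members of $\mathcal U_1\cup\dots\cup\mathcal U_i$. When $\mathcal V_{i+1}$ is formed from $\mathcal V_i$ and $\mathcal U_{i+1}$, the discarded cylinders, duplicates included, cover $G_i$. Hence
$$
w(\mathcal V_{i+1})\le w(\mathcal V_i)+w(\mathcal U_{i+1})-\psi(G_i),
$$
and by induction $w(\mathcal V_i)\le\psi(G_i)+\varepsilon$. The maximal members of $\bigcup_i\mathcal U_i$ cover $G$, and any finitely many of them belong to a single $\mathcal V_i$. So $\psi(G)\le\sup_i\psi(G_i)+\varepsilon$, as required.

The function $\psi$ is also monotone, and it is outer regular because cylinders are open. Choquet's theorem \cite[Theorem 30.13]{K} states that for a finite set function with these three properties on a compact metric space, the value on a Borel set is the supremum of the values on its compact subsets.

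Suppose that $\psi(A\cap\T_M)>0$. Then $\psi(F)>0$ for some compact $F\subset A\cap\T_M$. Start with total mass $\psi(F)$. Recursively divide the mass of each cylinder among its subcylinders $[\bt']$ of the next height, in proportion to $\psi(F\cap[\bt'])$. By subadditivity of $\psi$, each $[\bt]$ receives at most $\psi(F\cap[\bt])\le\ee^{s|\bt|}\bP[\bt]$. After normalisation, this defines an $s$-admissible measure on $F$, which contradicts $s<\gamma(A)$.\hfill$\Box$

\subsection{Proof of Lemma \ref{l:forget}}\label{a:2}

Put $g_q:=1$ and $g_{j-1}:=V^{(j)}g_j$. The kernels
$$
P_j(w,\dd v):=V^{(j)}(w,\dd v)\,g_j(v)/g_{j-1}(w)
$$
are Markov, satisfy $P_j(w,\cdot)\le\Lambda^2P_j(w',\cdot)$, and have product $\overline V$. Let $f\ge0$ be bounded and measurable. Then $\sup P_qf\le\Lambda^2\inf P_qf$. Applying any of the other kernels does not decrease the infimum, and multiplies the oscillation by at most $1-\Lambda^{-2}$. Hence $\sup\overline Vf\le(1+\chi_q)\inf\overline Vf$.\hfill$\Box$

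\end{document}
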